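\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=cyan,urlcolor=cyan]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Rel}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}

\title{Incompressible tori and torsion-free skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Classification:} Primary 57K31. Secondary 57K10.}

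\begin{document}

\begin{abstract}
We prove that every nonzero Dehn surgery on a hyperbolic twist knot has a torsion-free Kauffman bracket skein module over $\Z[A^{\pm1}]$. The $4$-surgery on the figure-eight knot contains an incompressible torus, so this disproves a conjecture of Przytycki from Kirby's problem list. A computation in the marked annulus gives a square presentation of the skein module of any surgery on a two-bridge knot, and transparent elements over finite fields show that the presentation is nondegenerate.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

To each oriented $3$-manifold $M$, Przytycki and Turaev attached the Kauffman bracket skein module $\Sk(M)$, which is a module over $R=\Z[A^{\pm1}]$ spanned by the framed links in $M$. At $A=-1$ it becomes a ring of functions on the $SL_2$ character variety of $M$ \cite{Bul97,PS00}. Character varieties detect many incompressible surfaces \cite{CS83}, and one of the oldest expectations in skein theory is that $\Sk(M)$ detects them as well, through its torsion.

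The first computations supported this picture. Hoste and Przytycki found that the skein module of a lens space is free \cite{HP93}, while that of $S^1\times S^2$ has torsion \cite{HP95}. The following two conjectures are due to Przytycki. The first belongs to Problem 1.92 of Kirby's list \cite{Kir97}, whose parts (E)--(G) concern torsion and are discussed in \cite{BD25}. The second is \cite[Conjecture 4.3]{Oht02}.

\begin{conjecture}\label{torus conjecture}
If $M$ contains an incompressible torus which is not parallel to the boundary, then $\Sk(M)$ has torsion.
\end{conjecture}

\begin{conjecture}\label{small conjecture}
If every closed incompressible surface in $M$ is parallel to the boundary, then $\Sk(M)$ is torsion-free.
\end{conjecture}

There is a good deal of evidence for Conjecture \ref{torus conjecture}. It holds for non-separating tori, and for separating tori when $\pi_1(M)$ has suitable representations, by work of Przytycki and Veve; see \cite{Prz99,BD25}. Belletti--Detcherry \cite{BD25} extended these criteria, proved the conjecture for Seifert manifolds, and showed that a closed manifold with infinitely many $SL_2(\C)$ characters always has torsion. This produced atoroidal manifolds with torsion, and further Haken examples were recently studied by Kalfagianni \cite{Kal26}. In the opposite direction, the skein module is free for exteriors of twist knots \cite{BL05} and of all two-bridge knots \cite{Le06}. Detcherry--Kalfagianni--Sikora \cite{DKS25} proved finite generation for the surgeries on the figure-eight knot with slope different from $0,\pm4$, and studied their dimensions over $\Q(A)$. As far as we know, no closed Haken manifold has previously been shown to have a torsion-free skein module.

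Our main tool comes from the theory at roots of unity. Bonahon--Wong \cite{BW16} discovered that a knot threaded by a suitable Chebyshev polynomial is transparent, meaning that it can be pushed through other strands. L\^e \cite{Le15} gave a skein-theoretic proof, and higher rank versions were found by Bonahon--Higgins \cite{BH24} and Higgins--Wu \cite{HW25}. The method of \cite{HW25} is to work in an annulus crossed by one strand. There the core loop is written in terms of the twist $T$ of the strand, and moving the loop from above the strand to below it only inverts the parameter in front of $T$.

The purpose of this paper is to apply the rank one case of this comparison to Dehn filling, and thereby to disprove Conjecture \ref{torus conjecture}.

\subsection{Main results}

Write $K(r)$ for the result of $r$-surgery on a knot $K\subset S^3$.

\begin{thm}\label{intro twist}(Theorem \ref{main theorem})
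Let $K$ be a hyperbolic twist knot and let $r$ be a nonzero rational number. Then $\Sk(K(r))$ is a torsion-free $\Z[A^{\pm1}]$-module.
\end{thm}

For every such $K$, one of $K(4)$ and $K(-4)$ contains an incompressible torus \cite{BrW01}. Hence Conjecture \ref{torus conjecture} fails for infinitely many closed irreducible manifolds, the simplest being the $4$-surgery on the figure-eight knot. Surfaces of higher genus need not produce torsion either. Indeed, a hyperbolic twist knot other than the figure-eight knot has a boundary slope different from $0,\pm4$, and the corresponding surgery is Haken \cite{HT85} and hyperbolic \cite{BrW01}. The slope $0$ has to be excluded, since $\Sk(K(0))$ has torsion by \cite{BD25}.

We deduce Theorem \ref{intro twist} from a criterion which applies to all two-bridge knots.

\begin{thm}(Theorem \ref{criterion})
Let $M$ be a Dehn surgery on a two-bridge knot. If $\pi_1(M)$ has only finitely many $SL_2(\overline{\F}_\ell)$ characters for each prime $\ell$, then $\Sk(M)$ is torsion-free. In particular, Conjecture \ref{small conjecture} holds for all irreducible surgeries on two-bridge knots.
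\end{thm}

The over and under formulas in the annulus enter the proof twice. Over $R$, their difference shows that twisting the two ends of an arc in the knot exterior gives the same result up to torsion. Together with a strong inversion of $K$, this cuts the handle slide relations down to $d+1$ families, where $2d+1$ is the determinant of $K$. The skein module of the exterior is also made of $d+1$ families, so we obtain a presentation $\varphi$ of $\Sk(M)$ which is square. Over a finite field the parameter $A$ is a root of unity, and transparency turns $\varphi$ into an honest square matrix of polynomials in one variable. Finiteness of the set of characters forces its determinant to be nonzero. An arithmetic lemma shows that these finite fields detect all torsion.

Our presentation generalizes the one found for lens spaces in \cite{HP93}, and the degree reduction in Lemma \ref{reduction} adapts an argument of L\^e \cite{Le06}. The use of Chebyshev threading to bring characters to bear on skein modules of closed manifolds follows \cite{DKS25,BD25}, where the ground field is $\C$.

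\section{Skein modules of two-bridge knot exteriors}

\subsection{Skein modules}

The module $\Sk(M)$ is spanned over $R$ by the isotopy classes of framed links in $M$, including the empty link, modulo the Kauffman bracket relations
\[
L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(A^2+A^{-2})L.
\]
If $B\subset\partial M$ is a finite set of points with framing vectors, then $\Sk(M;B)$ is defined in the same way from framed tangles with boundary $B$.

Let $I=[0,1]$. Diagrams on a surface $F$ represent vertically framed tangles in $F\times I$. A diagram is \emph{reduced} if it has no crossings and no contractible circles. Resolving crossings writes every tangle in terms of reduced diagrams, and the reduced diagrams without endpoints form a basis of $\Sk(F\times I)$ \cite{Prz99}.

Given a framed link $J$ and a polynomial $f$, we write $J^{[f]}$ for the result of threading $f$ along each component of $J$. This operation is linear in the polynomial on each component, and the monomial of degree $i$ replaces a component by $i$ parallel copies.

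\subsection{The exterior and its involution}

Let $P$ be a round disc with two round holes, symmetric about the horizontal axis, which passes through both holes. Denote the boundaries of the holes by $\partial_a,\partial_b$ and the outer boundary by $\partial_z$. Let $x,y,z$ be loops parallel to $\partial_a,\partial_b,\partial_z$. For the handlebody $H=P\times I$ we have $\Sk(H)=R[x,y,z]$. A vertical arc $\delta$ cuts $P$ into two pieces $P_a\supset\partial_a$ and $P_b\supset\partial_b$, and cuts $z$ into two arcs $z_a$ and $z_b$. Put $D=\delta\times I$.

Fix a two-bridge knot $K$ of determinant $2d+1$, with exterior $E$. We view $H$ as the exterior of one of the two trivial tangles making up $K$, so that $\partial_a\times I$ and $\partial_b\times I$ are meridional annuli in $\partial E$. The rest of $\partial H$ is a four-holed sphere $\Sigma$. The manifold $E$ is obtained from $H$ by attaching a $2$-handle along a curve $c\subset\Sigma$, whose geometric intersection number with $\partial D$ is $4d+2$.

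Let $\iota$ be the rotation of $H$ which reflects $P$ in the horizontal axis and sends $h\in I$ to $1-h$. It extends to an orientation-preserving involution of $E$, a strong inversion of $K$. On the torus $\partial E$ it is the elliptic involution, and its four fixed points there are the points where the axis meets $(\partial_a\cup\partial_b)\times\{\frac12\}$. We let $\iota$ act on a framed tangle by applying $\iota$ and then reversing the framing vector. This gives $R$-linear involutions of $\Sk(E)$ and of $\Sk(E;B)$, for $B$ any set of these fixed points with vertical framings. On a reduced diagram, $\iota$ acts by reflection.

\subsection{Reducing diagrams}

Let $B$ consist of zero or two of the fixed points. The map $\Sk(H;B)\to\Sk(E;B)$ is onto, so $\Sk(E;B)$ is spanned by reduced diagrams on $P$. We always place these so as to meet $\delta$ minimally.

\begin{lemma}\label{reduction}
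Let $u$ be a reduced diagram with boundary $B$. Suppose that $u\cap P_b$ contains at least $d+1$ arcs parallel to $z_b$, and that $u\cap P_a$ contains at least $d$ arcs parallel to $z_a$. Then in $\Sk(E;B)$, the diagram $u$ is a linear combination of reduced diagrams which meet $\delta$ in fewer points.
\end{lemma}

\begin{proof}
Let $n=|u\cap\delta|$, so that $n\ge 2d+2$. A tangle in $H$ which meets $D$ in fewer than $n$ points is a combination of diagrams of the required kind, as one sees by resolving its crossings.

The curve $\partial D$ cuts $\Sigma$ into two pairs of pants. Each contains a single class of essential arcs with both ends on $\partial D$, represented by half of $\partial_z\times\{h\}$. We may therefore assume that, outside a thin collar $D\times[-1,1]$, the curve $c$ consists of horizontal arcs in $\partial_z\times I$ parallel to $z_a$ or $z_b$, and that inside the collar it consists of $4d+2$ arcs running monotonically from one face to the other. Choose a subarc $U\subset c$ made of $2d+2$ of these monotone arcs, $d+1$ arcs on the $b$-side, and $d$ arcs on the $a$-side. The complementary subarc $U'$ meets $D$ in $2d$ points.

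We build a tangle $u'$ in $H$ which contains $U$. Outside the collar, start with $u$ and move its outermost $d+1$ arcs on the $b$-side and its outermost $d$ arcs on the $a$-side onto the corresponding arcs of $U$. Inside the collar, join the $n$ endpoints on one face to the $n$ endpoints on the other by a braid which contains the monotone arcs of $U$ and otherwise lies in the interior of $H$. To do this, shorten $U$ slightly at both ends and continue these ends to two of the $n-2d$ unused endpoints on the $a$-face.

Up to framing, $u'$ is isotopic in $H$ to the diagram $u$ with a braid inserted along $\delta$. Exactly one resolution of a braid has no turnback, and its coefficient is a power of $A$. Hence $u'$ is a unit multiple of $u$ plus tangles meeting $D$ in fewer than $n$ points. On the other hand, the core of the $2$-handle gives an isotopy in $E$ which replaces $U$ by $U'$ and fixes the rest of $u'$. The resulting tangle meets $D$ in $n-2$ points.
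\end{proof}

Adding a parallel copy of the meridian near $\partial E$ makes $\Sk(E)$ into an $R[x]$-module. L\^e \cite{Le06} proved that $\Sk(E)\otimes_{\Z}\C$ is free of rank $d+1$ over $\C[A^{\pm1}][x]$. We need the following integral form of this result.

\begin{proposition}\label{exterior}
The $R[x]$-module $\Sk(E)$ is free with basis $1,z,\dots,z^d$. The involution $\iota$ acts trivially on it.
\end{proposition}

\begin{proof}
The loops $x$ and $y$ are both meridians in $\partial E$, so they act in the same way. By Lemma \ref{reduction}, the elements $1,z,\dots,z^d$ span over $R[x]$. By L\^e's theorem they form a basis after tensoring with $\C$, so they are independent. Finally, reflection fixes each diagram $x^iz^j$.
\end{proof}

\subsection{Dehn filling}\label{filling section}

Write $M=K(r)=E\cup V$, where $V$ is a solid torus with core $\kappa$. The involution $\iota$ extends over $V$ so as to preserve $\kappa$. Its fixed set in $V$ consists of two arcs, each a diameter of a meridian disc on which $\iota$ acts as a reflection. Choose one of them, $\Delta$, having an endpoint $p$ on $\partial_a\times\{\frac12\}$, and let $p'$ be its other endpoint. Set
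\[
\Rel=\Sk(E;\{p,p'\}).
\]
Give $\Delta$ any framing which is vertical at $p$ and $p'$. Since $\iota$ reverses all normal vectors along $\Delta$, our action of $\iota$ fixes this framed arc.

The arc $\Delta$ meets $\kappa$ once. Push it off $\kappa$ within its meridian disc to get a framed arc $\Delta_1$. Then $\Delta_2=\iota\Delta_1$ is the push-off to the other side. Identifying $M\setminus\kappa$ with the interior of $E$, we define
\[
\cl\colon\Rel\to\Sk(E),\qquad \cl(u)=u\cup\Delta_1.
\]

\begin{lemma}\label{filling}
The map $\Sk(E)\to\Sk(M)$ is onto, and its kernel is $\cl\big((1-\iota)\Rel\big)$.
\end{lemma}

\begin{proof}
By general position, links and skein relations in $M$ can be moved off $\kappa$, and an isotopy of links crosses $\kappa$ finitely many times. After sliding along $\kappa$, each such crossing replaces $u\cup\Delta_1$ by $u\cup\Delta_2$, or the reverse, for some tangle $u$ in $E$. So the map is onto and its kernel is spanned by the differences $u\cup\Delta_1-u\cup\Delta_2$. This is the usual handle slide description \cite{HP93,Prz99}. Since $\iota$ acts trivially on $\Sk(E)$,
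\[
u\cup\Delta_2=\iota(u\cup\Delta_2)=\iota u\cup\Delta_1=\cl(\iota u).\qedhere
\]
\end{proof}

\section{Characters and finite fields}

\subsection{Character-finite manifolds}

\begin{definition}
A closed $3$-manifold $M$ is \emph{character-finite} if, for every prime $\ell$, the representations $\pi_1(M)\to SL_2(\overline{\F}_\ell)$ have only finitely many characters.
\end{definition}

\begin{lemma}\label{non-Haken}
A closed oriented irreducible manifold with no two-sided incompressible surface is character-finite.
\end{lemma}

\begin{proof}
This is the argument of Culler--Shalen \cite{CS83}, which works in any characteristic. If there are infinitely many characters, then some trace function is nonconstant on a curve of representations, and so has a pole at some discrete valuation of the function field. The group $\pi_1(M)$ then acts on the Bruhat--Tits tree of this valuation without a global fixed point. Such an action yields an essential sphere or a two-sided incompressible surface.
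\end{proof}

The converse fails, and this failure is the source of our counterexamples.

\begin{proposition}\label{twist finite}
If $K$ is a hyperbolic twist knot and $n$ is a nonzero integer, then $K(n)$ is character-finite.
\end{proposition}

\begin{proof}
See Appendix \ref{twist proof}.
\end{proof}

\subsection{Detecting torsion over finite fields}

Every maximal ideal $\m\subset R$ has a finite residue field, in which $A$ is a root of unity.

\begin{definition}
A maximal ideal $\m\subset R$ is \emph{odd} if $-A$ has odd order in $(R/\m)^\times$.
\end{definition}

\begin{lemma}\label{odd ideals}
Every non-unit of $R$ lies in an odd maximal ideal.
\end{lemma}

\begin{proof}
Suppose that $f\in R$ lies in no odd maximal ideal. Then $f\ne0$. Put $X=-A$. After multiplying by a unit, we may write $f=f_0\prod_i(X-\alpha_i)\in\Z[X]$ with $f_0\in\Z$ and $\alpha_i\in\C^\times$. For odd $n$, the ring $\Z[X]/(f,X^n-1)$ has no maximal ideal, so $f$ is invertible in $\Z[X]/(X^n-1)$. Taking the determinant of multiplication by $f$ gives
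\begin{equation}\label{resultant}
|f_0|^n\prod_i|\alpha_i^n-1|=1\qquad\text{for all odd }n\geq 1.
\end{equation}
In particular no $\alpha_i$ equals $1$. By Dirichlet's approximation theorem, there are infinitely many odd $n$ for which $\alpha_i^{n-1}$ is so close to $1$ that $|\alpha_i^n-1|\ge\frac12|\alpha_i-1|$, simultaneously for all $\alpha_i$ on the unit circle. For these $n$, the left side of \eqref{resultant} is bounded below by a positive constant times $\mu^n$, where $\mu=|f_0|\prod_i\max(1,|\alpha_i|)$. Thus $\mu=1$, and Kronecker's theorem shows that $\pm f$ is a product of cyclotomic polynomials. Each cyclotomic polynomial has a root in $\overline{\F}_2^{\times}$, where all elements have odd order. So $f$ has no cyclotomic factor, and $f=\pm1$.
\end{proof}

\begin{lemma}\label{torsion test}
Let $\psi\colon F_1\to F_0$ be a map of free $R$-modules of arbitrary ranks. If $\psi\otimes R/\m$ is injective for every odd maximal ideal $\m$, then the cokernel of $\psi$ is torsion-free.
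\end{lemma}

\begin{proof}
Since $R$ is a unique factorization domain, it is enough to show that every irreducible $f\in R$ acts injectively on the cokernel. Suppose that $fv=\psi(u)$, and choose an odd maximal ideal $\m$ containing $f$. The vector $u$ involves finitely many basis elements, say $s$ of them. The corresponding $s$ columns of $\psi$ are independent modulo $\m$, so they have an $s\times s$ minor outside $\m$, and hence outside $(f)$. These columns are therefore independent over the domain $R/(f)$. As $\psi(u)\equiv0$ modulo $f$, we get $u=fu'$ for some $u'\in F_1$. Then $v=\psi(u')$.
\end{proof}

\section{Annuli and torsion}

\subsection{Calculations in the marked annulus}

Consider an annulus crossed by one radial strand. Let $T$ be the diagram in which the strand winds once around the annulus, and let $l^*$ and $l_*$ be the diagrams in which the core loop is added over and under the radial strand. Diagrams are multiplied by nesting annuli. Resolving the single crossing gives, for a suitable direction of winding,
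\begin{equation}\label{one strand}
l^*=AT+A^{-1}T^{-1},\qquad l_*=A^{-1}T+AT^{-1}.
\end{equation}
These are the Kauffman bracket versions of the annular identities of \cite[Section 4]{HW25}; see also \cite{Le15}.

We also need an annulus crossed by two opposite radial strands. Let $\Theta$ be the diagram which rotates both strands by a half turn. Let $e_+$ be the diagram which joins the two inner endpoints through the lower half of the annulus and the two outer endpoints through the upper half, and let $e_-$ be its reflection. Resolving two crossings gives
\begin{equation}\label{two strands}
l^*=A^2\Theta+A^{-2}\Theta^{-1}+e_++e_-,\qquad l_*=A^{-2}\Theta+A^{2}\Theta^{-1}+e_++e_-.
\end{equation}

Let $Q_N$ be the Chebyshev polynomial determined by $Q_N(s+s^{-1})=s^N+s^{-N}$. By \eqref{one strand},
\begin{equation}\label{threaded}
Q_N(l^*)=A^NT^N+A^{-N}T^{-N},\qquad Q_N(l_*)=A^{-N}T^N+A^{N}T^{-N}.
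\end{equation}
When $A^N=-1$ these two elements agree. Applying this in a thin annular neighborhood of a knot $J$, we see that $J^{[Q_N]}$ can be pushed through any other strand without changing the skein class. This is the transparency of $J^{[Q_N]}$, and it holds over any $R$-algebra in which $A^N=-1$.

\subsection{The map $\varphi$}

We return to the setting of Section \ref{filling section}. For $u,u'\in\Rel$, write $u\equiv u'$ if $u-u'$ is a torsion element over $R$. Because $\Sk(E)$ is free, $u\equiv u'$ implies $\cl(u)=\cl(u')$.

Inserting annular diagrams in a collar of $\partial_a\times I$ defines operators on $\Rel$. We denote by $a^*$ and $a_*$ the operators given by $l^*$ and $l_*$. Each adds a meridian parallel to $\partial E$, on one side or the other of the circle $\partial_a\times\{\frac12\}$.

\begin{proposition}\label{generators}
There are an $R$-linear operator $t$ on $\Rel$ and elements $v_0,\dots,v_d\in\Rel$ with the following properties.
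\begin{enumerate}
\item The submodules $(1-\iota)\Rel$ and $\sum_{j=0}^dR[t]v_j$ have the same image in the quotient of $\Rel$ by its torsion submodule.
\item If $N$ is odd and $A^N=-1$ in an $R$-algebra $k$, then $Q_N(t)=Q_N(a^*)$ on $\Rel\otimes k$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are two cases, according to the position of $p'$.

\smallskip
\noindent\emph{Case 1: $p'$ lies on $\partial_b\times\{\frac12\}$.}
Define $b^*,b_*$ in the same way as $a^*,a_*$, and let $T_a,T_b$ be the commuting operators given by $T$ at the two endpoints. Fix an embedded arc $\sigma\subset P$ from $p$ to $p'$. The reduced diagrams are the elements $T_a^iT_b^{i'}z^j\sigma$ with $i,i'\in\Z$ and $j\ge0$. By Lemma \ref{reduction}, those with $j\le d$ span $\Rel$.

The meridians through $p$ and $p'$ cut $\partial E$ into two annuli. Each of these annuli carries one of the loops $a^*,a_*$ and one of the loops $b^*,b_*$, and these two loops are isotopic in a collar of that annulus. After replacing $T_b$ by its inverse if necessary, \eqref{one strand} gives
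\[
AT_a+A^{-1}T_a^{-1}=AT_b+A^{-1}T_b^{-1},\qquad
A^{-1}T_a+AT_a^{-1}=A^{-1}T_b+AT_b^{-1}.
\]
Subtracting $A^{-1}$ times the second equation from $A$ times the first, we obtain
\[
(A^2-A^{-2})(T_a-T_b)=0.
\]
Thus $T_au\equiv T_bu$ for all $u$, and the elements $T_a^iz^j\sigma$ with $0\le j\le d$ span $\Rel$ modulo torsion.

Reflection inverts $T_a$, fixes $z$, and changes $\sigma$ by twists at its two ends. Hence there is an integer $e$ such that
\[
(1-\iota)\,T_a^iz^j\sigma\equiv(T_a^i-T_a^{e-i})\,z^j\sigma\qquad\text{for all }i,j.
\]
Put $t=-(T_a+T_a^{-1})$. As $i$ varies, the Laurent polynomials $T_a^i-T_a^{e-i}$ span $R[t]\,\omega$, where $\omega=T_a^h(T_a-T_a^{-1})$ if $e=2h$, and $\omega=T_a^h(T_a-1)$ if $e=2h+1$. So (1) holds with $v_j=\omega z^j\sigma$. If $N$ is odd and $A^N=-1$, then \eqref{threaded} gives $Q_N(a^*)=-(T_a^N+T_a^{-N})=Q_N(t)$, which is (2).

\smallskip
\noindent\emph{Case 2: $p'$ lies on $\partial_a\times\{\frac12\}$.}
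Now the meridian through $p$ and $p'$ cuts $\partial E$ into a single annulus. The operators $a^*$ and $a_*$ are therefore equal, and both agree with the operator which adds the loop $y$. Call this operator $t$. It commutes with $\iota$, and (2) is immediate. By \eqref{two strands},
\[
(A^2-A^{-2})(\Theta-\Theta^{-1})=0,
\]
so $\Theta u\equiv\Theta^{-1}u$ for all $u$.

Let $u_+$ and $u_-$ be the arcs from $p$ to $p'$ parallel to the two halves of $\partial_a$. Let $\beta$ be an arc from $p$ to $p'$ which separates $\partial_b$ from $\partial_z$, obtained from the symmetric such arc by turning its endpoints a quarter turn. Then $\iota u_\pm=u_\mp$ and $\iota\beta=\Theta^{\pm1}\beta$. The reduced diagrams are $x^iy^{i'}z^ju_\pm$ and $y^{i'}z^j\Theta^i\beta$. In a diagram of the first kind, each loop $x$ can be moved to $a^*$. By Lemma \ref{reduction}, the quotient of $\Rel$ by torsion is therefore spanned over $R[t]$ by
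\[
z^ju_\pm\quad(0\le j\le d)\qquad\text{and}\qquad z^j\beta,\ \ \iota(z^j\beta)\quad(0\le j<d).
\]
Closing up $\beta$ along the two halves of $\partial_a$ yields the loops $z$ and $y$. Applying \eqref{two strands} to $z^j\beta$, and interchanging the names of $u_\pm$ if necessary, we get
\[
t\,z^j\beta\equiv(A^2+A^{-2})\,\iota(z^j\beta)+z^{j+1}u_++t\,z^ju_-.
\]
This relation and its image under $\iota$ allow us to remove the generators $z^ju_\pm$ with $j\geq1$, by induction on $j$. The remaining generators form $d+1$ pairs which are exchanged by $\iota$. So (1) holds with $v_j=(1-\iota)z^j\beta$ for $j<d$, and $v_d=(1-\iota)u_+$.
\end{proof}

Regard $R[t]$ as a polynomial ring, and define the $R$-linear map
\[
\varphi\colon R[t]^{d+1}\longrightarrow\Sk(E)\cong R[x]^{d+1},\qquad
\varphi(f_0,\dots,f_d)=\sum_{j=0}^d\cl\big(f_j(t)v_j\big).
\]
In general $\varphi$ does not carry multiplication by $t$ to multiplication by $x$, because the closing arc $\Delta_1$ lies between the added meridian and $\partial E$. Transparency removes this obstruction.

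\begin{thm}\label{presentation}
The cokernel of $\varphi$ is $\Sk(M)$. Moreover, if $N$ is odd and $A^N=-1$ in an $R$-algebra $k$, then
\begin{equation}\label{linearity}
\varphi\big(Q_N(t)\,f\big)=Q_N(x)\,\varphi(f)\qquad\text{for all }f\in k[t]^{d+1}.
\end{equation}
\end{thm}

\begin{proof}
The first claim follows from Lemma \ref{filling} and Proposition \ref{generators}(1), since $\cl$ kills torsion. For the second, let $u\in\Rel\otimes k$. By Proposition \ref{generators}(2), the element $\cl(Q_N(t)u)$ is the union of $\cl(u)$ with a meridian threaded by $Q_N$. This threaded meridian is transparent, so we may push it through the closing arc and out to $\partial E$. The result is $Q_N(x)\cl(u)$.
\end{proof}

\subsection{Transparent elements and characters}

We use two known results. First, at $A=-1$ the class of a framed knot $J\subset H$ in $\Z[x,y,z]$ depends only on the conjugacy class $g\in\pi_1(H)$ which it represents, and it is the polynomial $\tau_g$ expressing $-\tr\rho(g)$ in terms of $-\tr\rho$ of the three boundary loops, for $\rho\colon\pi_1(H)\to SL_2$ \cite{Bul97,PS00}. Second, let $N$ be odd and let $\zeta\in\C$ be such that $-\zeta$ has order $N$. Then $J\mapsto J^{[Q_N]}$ is a well-defined linear map from the skein module of a thickened surface at $A=-1$ to its skein module at $A=\zeta$ \cite{BW16,Le15}.

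\begin{lemma}\label{annihilator}
Suppose that $M$ is character-finite. Let $\m$ be an odd maximal ideal, let $k=R/\m$, and let $N$ be the order of $-A$ in $k$. Then there is a nonzero polynomial $f$ over $k$ such that $f(Q_N(x))\cdot\Sk(E)\otimes k$ maps to zero in $\Sk(M)\otimes k$.
\end{lemma}

\begin{proof}
For a framed link $J\subset M$, define an operator on $\Sk(M)\otimes k$ by
\[
\Phi(J)(L)=J^{[Q_N]}\cup L,
\]
where $L$ is first moved off $J$. By transparency this is well defined and depends only on the isotopy class of $J$ in $M$. Also $\Phi(J\cup J')=\Phi(J)\Phi(J')$.

Suppose that an integer combination $\sum n_iJ_i$ of links in $H$ vanishes at $A=-1$. Then $\sum n_iJ_i^{[Q_N]}$ vanishes in the skein module of $H$ over $\C$ at $A=\zeta$. Since $\Sk(H)$ is free, it already vanishes over $\Z[\zeta]$. There is a ring map $\Z[\zeta]\to k$ sending $\zeta$ to $A$, so it vanishes over $k$ as well. Every link $L\subset M$ can be moved off $H$, which is a neighborhood of a graph. Therefore $\sum n_i\Phi(J_i)=0$. We conclude that $\Phi$ defines an action of $k[x,y,z]$ on $\Sk(M)\otimes k$.

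The manifold $M$ is obtained from $H$ by attaching two $2$-handles and a $3$-handle. Let $r_1,r_2\in\pi_1(H)$ be the corresponding relators. For any $g\in\pi_1(H)$, a handle slide gives knots in $H$ which represent $g$ and $r_ig$ and are isotopic in $M$. Hence the action factors through
\[
\mathcal O=k[x,y,z]\big/\big(\tau_{r_ig}-\tau_g\ :\ g\in\pi_1(H),\ i=1,2\big).
\]
A point of $\mathcal O$ over $\overline k$ is the character of a representation $\rho\colon\pi_1(H)\to SL_2(\overline k)$ satisfying $\tr\rho(r_ig)=\tr\rho(g)$ for all $g$. We may take $\rho$ to be irreducible or diagonal. If it is irreducible, its image spans all $2\times2$ matrices, so $\rho(r_i)=1$. If it is diagonal, then $\tr\rho(r_i)=2$ again gives $\rho(r_i)=1$. Thus every point of $\mathcal O$ is a character of $\pi_1(M)$. There are finitely many of these, so $\mathcal O$ is finite-dimensional over $k$, and $f(x)=0$ in $\mathcal O$ for some nonzero $f$. The lemma follows because $\Sk(E)\to\Sk(M)$ carries multiplication by $Q_N(x)$ to the operator $\Phi(x)$.
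\end{proof}

\subsection{Torsion-free skein modules}

We can now prove the results stated in the introduction.

\begin{thm}\label{criterion}
Let $M$ be a Dehn surgery on a two-bridge knot. If $M$ is character-finite, then $\Sk(M)$ is torsion-free. This applies in particular when $M$ is irreducible and contains no two-sided incompressible surface.
\end{thm}

\begin{proof}
Let $\m$ be an odd maximal ideal, let $k=R/\m$, and let $N$ be the order of $-A$ in $k$. Then $A^N=-1$. Let a variable $\theta$ act on $k[t]^{d+1}$ by $Q_N(t)$ and on $k[x]^{d+1}$ by $Q_N(x)$. Since $Q_N$ is monic of degree $N$, both are free $k[\theta]$-modules of rank $N(d+1)$. By \eqref{linearity}, the map $\varphi\otimes k$ is given by a square matrix over $k[\theta]$. Its cokernel is $\Sk(M)\otimes k$, which is killed by a nonzero polynomial in $\theta$ by Lemma \ref{annihilator}. The matrix therefore has nonzero determinant, and $\varphi\otimes k$ is injective.

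The source and target of $\varphi$ are free over $R$, so Lemma \ref{torsion test} shows that $\Sk(M)$ is torsion-free. The last sentence of the theorem follows from Lemma \ref{non-Haken}.
\end{proof}

\begin{thm}\label{main theorem}
If $K$ is a hyperbolic twist knot and $r\in\Q$ is nonzero, then $\Sk(K(r))$ is torsion-free. Consequently, Conjecture \ref{torus conjecture} is false.
\end{thm}

\begin{proof}
If $r$ is an integer, then $K(r)$ is character-finite by Proposition \ref{twist finite}. Otherwise $K(r)$ is irreducible and contains no two-sided incompressible surface, by Hatcher--Thurston \cite{HT85}. In both cases Theorem \ref{criterion} applies. Finally, one of the closed manifolds $K(\pm4)$ contains an incompressible torus \cite{BrW01}.
\end{proof}

\appendix

\section{Characters of surgeries on twist knots}\label{twist proof}

This appendix contains the proof of Proposition \ref{twist finite}. We use Riley's coordinates \cite{Ril84}. Formula \eqref{longitude} for the longitude is equivalent to one of Hoste--Shanahan \cite{HS04}, and we derive it here because we need it in every characteristic.

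Up to mirror image, a twist knot has group
\[
\langle a,b\mid Wa=bW\rangle,\qquad W=w^j,\qquad w=ab^{-1}a^{-1}b,
\]
for some $j\in\Z$. The meridian is $a$ and the longitude is $\lambda=W^*W$, where $W^*$ is obtained from $W$ by exchanging $a$ and $b$. The values $j=0$ and $j=-1$ give the unknot and the trefoil, so we assume that $j\neq0,-1$.

Let $k$ be an algebraically closed field. For $m\in k^\times$ and $u\in k$, put $g=m^2-1$ and
\[
a=\begin{pmatrix}m&1\\0&m^{-1}\end{pmatrix},\qquad
b=\begin{pmatrix}m&0\\-u&m^{-1}\end{pmatrix},\qquad\text{so that}\qquad
w=\begin{pmatrix}(1+u)^2-um^2&(g-u)/m\\-u(g-u)/m&1-um^{-2}\end{pmatrix}.
\]
The matrix $W$ is a linear combination of $1$ and $w$. Hence $W_{12}$ is a multiple of $w_{12}$, and
\begin{equation}\label{entries}
W_{21}=-uW_{12},\qquad w_{12}(W_{11}-W_{22})=W_{12}(w_{11}-w_{22}).
\end{equation}
Define $f_j=W_{11}-(m-m^{-1})W_{12}$. The Cayley--Hamilton theorem gives $f_{j+1}=(\tr w)f_j-f_{j-1}$, where
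\[
f_0=1,\qquad f_{-1}=m^2-1+m^{-2}-u,\qquad \tr w=u^2+(2-m^2-m^{-2})u+2.
\]
In particular, $f_j$ has leading coefficient $\pm1$ as a polynomial in $u$.

Let $\mathbf e=(1,0)^{\mathsf T}$ and $\mathbf v=(m-m^{-1},-u)^{\mathsf T}$. Every irreducible representation of the knot group is conjugate to one of the above form with $u\ne0$. The relation $Wa=bW$ then shows that $W\mathbf e$ is an eigenvector of $b$ with eigenvalue $m$, and so is a multiple of $\mathbf v$. By \eqref{entries}, this means that $f_j=0$.

\begin{lemma}\label{nonvanishing}
At every point $(m,u)\in k^\times\times k$ with $f_j=0$, the three quantities
\[
g-u,\qquad g+m^2u,\qquad \eta=(m-m^{-1})^2-u
\]
are nonzero, and
\begin{equation}\label{longitude}
\lambda\,\mathbf e=\frac{g-u}{g+m^2u}\,\mathbf e.
\end{equation}
\end{lemma}

\begin{proof}
At such a point $W\mathbf e=W_{12}\mathbf v$. Thus $W_{12}\neq0$, and so $g-u=mw_{12}\ne0$. Substituting $W_{11}=(m-m^{-1})W_{12}$ and \eqref{entries} into $mw_{12}=mw_{12}\det W$ gives
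\begin{align*}
g-u&=W_{12}^2\Big[\big((m-m^{-1})^2+u\big)(g-u)-gu\big(u+2-m^2+m^{-2}\big)\Big]\\
&=W_{12}^2\,\eta\,(g+m^2u).
\end{align*}
This proves the first claim. The matrix $C=a+b-(m+m^{-1})$ satisfies $Ca=bC$, $Cb=aC$, $C^2=\eta$ and $C\mathbf e=\mathbf v$. Therefore $W^*=CWC^{-1}$, and
\[
\lambda\mathbf e=W_{12}\,CWC^{-1}\mathbf v=W_{12}\,CW\mathbf e=W_{12}^2\,C\mathbf v=W_{12}^2\,\eta\,\mathbf e.
\]
Comparing the two displays gives \eqref{longitude}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twist finite}]
Since $H_1(K(n))$ is finite, there are finitely many reducible characters over $k$. Suppose that there are infinitely many irreducible ones. They satisfy $a^n\lambda=1$, so by \eqref{longitude} the equation
\[
(m^n+m^2)\,u=(m^n-1)\,g
\]
holds on an entire irreducible component $Y$ of the curve $f_j=0$. The function $m$ is nonconstant on $Y$, because $\pm f_j$ is monic in $u$. The right side of the equation is therefore nonzero on $Y$, and $u$ is a rational function of $m$. As a root of $f_j$ it is integral over $k[m^{\pm1}]$, so $u\in k[m^{\pm1}]$.

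By Lemma \ref{nonvanishing}, the Laurent polynomials $g-u$, $g+m^2u$ and $\eta$ have no zeros in $k^\times$. Hence they are monomials. The identity
\[
m^2(g-u)+(g+m^2u)=m^4-1
\]
leaves two possibilities. If $m^2(g-u)=m^4$, then $u=-1$ and $\eta=m^2-1+m^{-2}$, which is not a monomial. If $m^2(g-u)=-1$, then $u=m^2-1+m^{-2}$. In this case $f_{-1}=0$ on $Y$, and $\tr w=u+2$ is nonconstant. By the recursion, for $j\neq-1$ the restriction of $\pm f_j$ to $Y$ is a monic polynomial in $\tr w$. It cannot vanish identically, which contradicts the choice of $Y$.
\end{proof}

\end{document}
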